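# Representation growth of $\mathrm{SL}_4(\mathbb Z)$, $\mathrm{SL}_5(\mathbb Z)$, $\mathrm{Sp}_4(\mathbb Z)$, $G_2(\mathbb Z)$, and of arithmetic groups of large rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a group $\Gamma$, let $\alpha(\Gamma)$ be the abscissa of convergence of $\zeta_\Gamma(s)=\sum_\tau(\dim\tau)^{-s}$. Here $\tau$ runs over the finite-dimensional irreducible complex representations, taken to be continuous if $\Gamma$ is profinite.

Throughout, $\Phi$ is an irreducible root system of rank $r$ and **dual** Coxeter number $h$. The corresponding simply connected Chevalley group is $\mathbf G$. Its Lie algebra $\mathfrak g$ has dimension $N$ and Killing form $\kappa$.

Avni, Klopsch, Onn and Voll [AKOV2] proved that all arithmetic groups in characteristic zero with absolute root system $\Phi$ and finite congruence kernel have the same abscissa, $\alpha_\Phi=\alpha(\prod_p\mathbf G(\mathbb Z_p))$. They posed the problem of determining it. To my knowledge, the best previous results are as follows.

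- The only known values are $\alpha_{A_1}=2$ [LL] and $\alpha_{A_2}=1$ [AKOV1].
- The best upper bounds are $\alpha_\Phi\le2$ and $\alpha(\mathbf G(\mathbb Z_p))<2$. They are due to Budur [Bu] in type $A$ and to Herbig, Schwarz and Seaton [HSS] in general, following Aizenbud and Avni [AA].
- Larsen and Lubotzky [LL] proved $\alpha(\mathbf G(\mathbb Z_p))\ge1/15$. For $\mathrm{SL}_n$ their construction gives a bound tending to $2/11$.
- For odd $p$ and $n\le4$, one has $\alpha(\mathrm{SL}_n(\mathbb Z_p))=2/n$ [Ja, AKOV1, Zo].

We solve the problem for four further root systems, which completes rank two.

**Theorem A.** For $\Phi=A_3,A_4,B_2,G_2$ we have $\alpha_\Phi=(r+1)/|\Phi^+|$. In particular,
$$\alpha(\mathrm{SL}_4(\mathbb Z))=\tfrac23,\quad \alpha(\mathrm{SL}_5(\mathbb Z))=\tfrac12,\quad \alpha(\mathrm{Sp}_4(\mathbb Z))=\tfrac34,\quad \alpha(G_2(\mathbb Z))=\tfrac12 .$$

For general $\Phi$, put
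$$\vartheta(h)=\max\Big\{\frac{8h}{7h^2+2h-1},\ \frac{9(h+1)}{8(7h-1)}\Big\}.$$

**Theorem B.**

1. For all $\Phi$ and $p$, we have $\alpha(\mathbf G(\mathbb Z_p))\le2\vartheta(h)$ and $\alpha_\Phi\le2\vartheta(h)+\frac1{h-1}$.
2. If $\Phi\ne A_1,A_2$, then $\alpha_\Phi\le3/4$. This is sharp.
3. As $r\to\infty$,
$$0.25\le\liminf\alpha_\Phi\le\limsup\alpha_\Phi\le0.294,$$
and the same holds for $\alpha(\mathbf G(\mathbb Z_p))$. Moreover, $\alpha(\mathrm{SL}_n(\mathbb Z_p))\ge\lfloor n^2/4\rfloor/(n^2-1)$ for all $n\ge2$.

The remaining values of $\alpha_\Phi$ are not determined here. I expect that they tend to $1/4$, but I do not prove this.

**Method.** As in Stasinski and Voll [SV], the orbit method reduces the count of representations to the elementary divisors of a commutator matrix (see also [Ja, AKOV1]). In [SV] the groups are nilpotent, the matrices form prehomogeneous vector spaces, and the count is exact. For simple Lie algebras no exact count is available in general. However, the group of conjugations, translations and dilations of $\mathfrak g$ acts with a dense orbit on a compactification of the space of commutator matrices. We attach one boundary orbit to the largest candidate pole (§3). We then bound that pole using invariant theory in a loop algebra (§§4–5).

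We write $t_+=\max(t,0)$.

## 2. The commutator matrix at infinity

For $x\in\mathfrak g(\mathbb Q_p)$, let $H(x)$ be the largest absolute value of a minor of $\operatorname{ad}x$, including the empty minor $1$. Put $L=\mathfrak g(\mathbb Z_p)$, give $L$ volume $1$, and set
$$\mathcal Z_p(s)=\int_{\mathfrak g(\mathbb Q_p)}H(x)^{-1-s/2}\,dx .$$

The Killing form identifies $\operatorname{ad}x$ with the commutator matrix of $L$. So for large $p$,
$$\mathcal Z_p(s)=\sum_{\Psi\in\widehat L}|L:L_\Psi|^{-1-s/2},\tag{2.1}$$
where $\widehat L$ is the character group and $L_\Psi$ is the radical of $\Psi([\cdot,\cdot])$. For every $p$, the orbit method [Ja, AKOV1] expresses the zeta function of a small congruence subgroup as the corresponding sum for its Lie lattice. That sum agrees with $\mathcal Z_p(s)$ up to bounded factors. Since $\alpha$ is a commensurability invariant [LL], **$\alpha(\mathbf G(\mathbb Z_p))$ is the abscissa of convergence of $\mathcal Z_p$.**

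The next bound develops the observation of [LL] that balls in the building produce many representations.

**Proposition 2.1.** Let $y$ be a rational cocharacter with $0\le\gamma(y)\le\frac12$ for all $\gamma\in\Phi^+$. Then
$$\alpha(\mathbf G(\mathbb Z_p))\ge\frac2N\sum_{\gamma\in\Phi^+}\gamma(y).$$

*Proof.* Write $\Sigma$ for the sum and $G=\mathbf G(\mathbb Z_p)$. Let $U$ be a nonempty compact open set of regular elements in the Lie algebra of an anisotropic maximal torus. For $k\in\mathbb N$ with $ky$ integral, put
$$S_k=p^{-k}\operatorname{Ad}(Gp^{ky}G)\,U .$$
The double coset has volume $\gg p^{k\Sigma}$. By the Weyl integration formula, $\operatorname{vol}S_k\gg p^{k(N+\Sigma)}$.

For $g$ in the double coset, the elementary divisors of $\operatorname{Ad}g^{\pm1}$ have absolute values at least $p^{-k/2}$, with product $1$. So the $j\times j$ minors of $\operatorname{Ad}g^{\pm1}$ have absolute value at most $p^{k(N-j)/2}$. Hence those of $\operatorname{ad}x$, for $x\in S_k$, are $\ll p^{kj}p^{k(N-j)}=p^{kN}$. Thus $\mathcal Z_p(s)\gg p^{k(\Sigma-sN/2)}$, and we let $k\to\infty$. ∎

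From here to the end of §5, $\mathfrak g$ is complex. Let
$$\mathfrak d=\mathfrak g[\epsilon]/(\epsilon^2),\qquad D=\mathbf G(\mathbb C[\epsilon]/(\epsilon^2)),\qquad \widetilde D=D\rtimes\mathbb C^\times,$$
where $\mathbb C^\times$ rescales $\epsilon$. Let $(X,X')$ be the coefficient of $\epsilon$ in $\kappa(X,X')$. A subspace equal to its own orthogonal for this form is called *Lagrangian*.

The graphs $\{X+\epsilon[x,X]:X\in\mathfrak g\}$ are Lagrangian subalgebras, and $\widetilde D$ acts on the parameter $x$ by conjugations, translations and dilations. The variety of Lagrangian subalgebras of $\mathfrak d$ is studied in [EL].

Take the closure of the set of graphs in the Grassmannian, and apply equivariant resolution over $\mathbb Q$. This gives a smooth projective $\widetilde D$-variety $Y\supset\mathfrak g$ whose boundary $\bigcup E_i$ has simple normal crossings. Let $\mathcal L$ be the Plücker bundle on $Y$, and let $s_0$ be the invariant section given by projection to $\bigwedge^N(\mathfrak d/\epsilon\mathfrak g)$. Its zero set is the whole boundary. The Plücker coordinates divided by $s_0$ are, up to sign, the minors of $\operatorname{ad}x$.

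Define integers $d_i>0$ and $e_i$ by
$$\operatorname{ord}_{E_i}s_0=d_i,\qquad \operatorname{ord}_{E_i}dx=-(d_i+e_i+1),$$
and put
$$\theta=\max_i\frac{e_i}{d_i},\qquad \theta^*=\max_i\frac{e_i+1}{d_i}.$$

In local coordinates, $E_i$ contributes to $\mathcal Z_p(s)$ a geometric series in $p^{e_i-sd_i/2}$. The standard estimates for such integrals, with Denef's formula for large $p$ (see [CT]), give
$$\mathcal Z_p(s)<\infty\ \text{ if } s>2\theta,\qquad \sum_p(\mathcal Z_p(s)-1)<\infty\ \text{ if } s>2\theta^*.\tag{2.2}$$
By Proposition 2.1, $\theta>0$.

## 3. An extremal Lagrangian subalgebra

Fix a maximal torus $T$ with Lie algebra $\mathfrak t$. A rational cocharacter $y$ grades $\mathfrak d$: give $\epsilon^k\mathfrak g_\gamma$ degree $k+\gamma(y)$, for $\gamma\in\Phi\cup\{0\}$.

For a subspace $V\subset\mathfrak d$, let $\operatorname{gr}_yV$ be the span of the lowest-degree components of its elements, and put
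$$\operatorname{wt}_yV=\sum_\nu\nu\dim(\operatorname{gr}_yV)_\nu .$$
This is the lowest degree occurring in the Plücker vector $v_V$.

**Proposition 3.1.** There are a Lagrangian subalgebra $\mathfrak h\subset\mathfrak d$ with $\mathfrak h\cap\epsilon\mathfrak g\ne0$ and a subalgebra $\mathfrak n\subset\mathfrak d$ normalising $\mathfrak h$, such that
$$\operatorname{wt}_y(g\mathfrak n)\ge(1+\theta)\operatorname{wt}_y(g\mathfrak h)\qquad\text{for all }g\in D\text{ and all }y.$$

*Proof.* Put $\sigma=1+\theta$, and choose an even $m>0$ with $m\sigma\in\mathbb Z$. The rational section $(dx)^m s_0^{m\sigma}$ of $K_Y^m\otimes\mathcal L^{m\sigma}$ has order $m(\theta d_i-e_i-1)\ge-m$ along $E_i$. Under pullback by $g\in\widetilde D$ it is multiplied by $\det\operatorname{Ad}g$.

Call $E_i$ extremal if this order is $-m$. Let $W$ be a component of a nonempty intersection of as many extremal divisors as possible. It is $\widetilde D$-stable because $\widetilde D$ is connected. The iterated residue along $W$ is a nonzero rational section $\omega_W$ of $K_W^m\otimes\mathcal L^{m\sigma}$ with the same transformation law. Its poles lie on a normal crossings divisor and have order less than $m$. So, for a Hermitian metric on $\mathcal L$, the density $|\omega_W|^{2/m}$ has finite mass.

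By Rosenlicht's theorem, there are invariant rational functions $f_1,\dots,f_j$ defining a submersion on a dense invariant open subset of $W$, whose fibres are finite unions of orbits. Divide $\omega_W$ by $(df_1\wedge\dots\wedge df_j)^m$ and apply Fubini's theorem. We obtain an orbit $O=\widetilde Dw$ with a nonzero section $\omega$ of $K_O^m\otimes\mathcal L^{m\sigma}$, again of finite mass and with the same transformation law.

Let $\mathfrak h$ be the image of $w$ in the Grassmannian. It meets $\epsilon\mathfrak g$ because $s_0(w)=0$. Let $\widetilde{\mathfrak n}$ be the Lie algebra of the stabiliser of $w$, and put $\mathfrak n=\widetilde{\mathfrak n}\cap\mathfrak d$.

Work on the normalisation of the closure of $O$. Finite mass forces $\omega$ to have poles of order less than $m$ along the boundary divisors. Let $k=\dim O$ and $X_1,\dots,X_k\in\operatorname{Lie}\widetilde D$. Their vector fields are tangent to these divisors, so their wedge product vanishes there. Thus $\omega(X_1,\dots,X_k)$ is a regular section of $\mathcal L^{m\sigma}$ on a projective variety, and its norm is bounded.

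By the transformation law, the $m$-th root of this norm at $gw$ is a fixed nonzero multiple of
$$\|gv_{\widetilde{\mathfrak n}}\wedge X_1\wedge\dots\wedge X_k\|\big/\|gv_{\mathfrak h}\|^\sigma .$$
Letting the $X_i$ run over a basis gives $\|gv_{\widetilde{\mathfrak n}}\|\ll\|gv_{\mathfrak h}\|^\sigma$ on $\widetilde D$.

If $\mathfrak n\ne\widetilde{\mathfrak n}$, then $v_{\mathfrak n}$ is the contraction of $v_{\widetilde{\mathfrak n}}$ with an invariant linear form. So in either case $\|gv_{\mathfrak n}\|\ll\|gv_{\mathfrak h}\|^\sigma$. Now replace $g$ by $(t^{ly},t^l)g$, where $l\in\mathbb N$ and $ly$ is integral, and let $t\to0$. ∎

## 4. A balanced grading

Following Kempf [Ke], choose $g\in D$ and $y$ to maximise
$$\operatorname{wt}_y(g\mathfrak h)-\tfrac12\kappa(y,y).\tag{4.1}$$
As $g$ varies, only finitely many functions $y\mapsto\operatorname{wt}_y(g\mathfrak h)$ occur, and each is a minimum of integral affine functions. So the maximum exists and is attained at a rational $y$.

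Replacing $(\mathfrak h,\mathfrak n)$ by $(g\mathfrak h,g\mathfrak n)$, we may assume $g=1$. Put $c=\operatorname{wt}_y\mathfrak h$. Comparison with $y=0$ shows that $c>0$.

We now pass to the loop algebra $\widehat{\mathfrak g}=\mathfrak g[\epsilon,\epsilon^{-1}]$, as Stolin does for rational $r$-matrices [St]. Extend the grading and the form $(\cdot,\cdot)$ by the same formulas. The form pairs degree $\nu$ with degree $1-\nu$. The space
$$J^1=\operatorname{gr}_y\mathfrak h\oplus\epsilon^2\mathfrak g[\epsilon]$$
is a graded Lagrangian subalgebra of $\widehat{\mathfrak g}$.

Let $X\mapsto-X^*$ be a compact conjugation of $\mathfrak g$ preserving $\mathfrak t$. On $\widehat{\mathfrak g}$ define
$$(\epsilon^kX)^*=\epsilon^{-k}X^*,\qquad \overline X=\epsilon X^*,\qquad \langle X,X'\rangle=(X,\overline{X'}).$$
The last form is positive definite and Hermitian, and $(\operatorname{ad}X)^*=\operatorname{ad}X^*$. Setting $\epsilon=1$ identifies $\bigoplus_{t\le\nu<t+1}\widehat{\mathfrak g}_\nu$ isometrically with $\mathfrak g$, for any $t$. All operator norms below are Hilbert–Schmidt norms.

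The subalgebra $\widehat{\mathfrak g}_0$ is the Lie algebra of a connected reductive group $G_0\supset T$. This group acts on $\widehat{\mathfrak g}$ preserving the bracket, the grading and $(\cdot,\cdot)$.

For a large integer $R$, put $f(\nu)=\min(1,(R-\nu)_+)$. Then
$$\sum_{k\ge2}f(k+t)=R-2-t\qquad(t\le R-2).\tag{4.2}$$
For $J$ in the closure of $G_0J^1$, let $P_\nu$ be the orthogonal projection onto $J_\nu$, and let $P=\sum P_\nu$. Define
$$\mu_J(X)=\sum_\nu f(\nu)\operatorname{tr}(P_\nu\operatorname{ad}X)\qquad(X\in\widehat{\mathfrak g}_0).$$
This does not depend on the large integer $R$, since $\operatorname{ad}X$ is traceless on $\mathfrak g$.

**Lemma 4.1.** Some $J$ in the closure of $G_0J^1$ has $\mu_J=0$.

*Proof.* For sufficiently divisible $m$, put $v=\bigotimes_\nu v_{J^1_\nu}^{\otimes mf(\nu)}$. If $0\notin\overline{G_0v}$, then a vector of least norm in $\overline{G_0v}$ gives the required $J$, by differentiating the norm as in [KN].

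Otherwise, by the Hilbert–Mumford criterion, a one-parameter subgroup drives $v$ to $0$. The group $G_0$ has a Borel subgroup $B_0$ with $T\subset B_0\subset\mathbf G(\mathbb C[\epsilon])$. Conjugating the one-parameter subgroup inside its own parabolic subgroup, we may assume it lies in $B_0$. So there are $b\in B_0$ and a cocharacter $\xi$ of $T$ that is positive on all weights of $bv$.

By (4.2), the summand $\epsilon^2\mathfrak g[\epsilon]$ contributes
$$m\sum_{\gamma\in\Phi}(R-2-\gamma(y))\gamma(\xi)=-m\kappa(y,\xi)$$
to each of these weights. Thus every $T$-weight $\chi$ of the Plücker vector of $b\operatorname{gr}_y\mathfrak h=\operatorname{gr}_y(b\mathfrak h)$ satisfies $\chi(\xi)>\kappa(y,\xi)$. Then $(b,\,y+t\xi)$ increases (4.1) for small $t>0$, a contradiction. ∎

Fix such a $J$. It is a graded Lagrangian subalgebra, and its Hermitian orthogonal complement is $\overline J$. Its normaliser $\mathcal N$ is the orthogonal of $[J,J]$ for $(\cdot,\cdot)$. If $\mathcal A$ denotes the Hermitian complement of $[J,J]$ in $J$, then
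$$\mathcal N=J\oplus\overline{\mathcal A}.$$

The next identity is a form of the usual computation of the affine Kac–Moody cocycle.

**Lemma 4.2.** If $X\in\mathcal N$ has degree $b$, then $\|(1-P)\operatorname{ad}(X^*)P\|^2=b\|X\|^2$.

*Proof.* Put $A=\operatorname{ad}X$. Since $AJ\subset J$, we have $\|PA^*P_\nu\|=\|AP_{\nu-b}\|$. Hence, for large $R$,
$$\begin{aligned}0=\mu_J([X,X^*])&=\sum_\nu f(\nu)\big(\|A^*P_\nu\|^2-\|AP_\nu\|^2\big)\\&=\|(1-P)A^*P\|^2-\sum_\nu\big(f(\nu)-f(\nu+b)\big)\|AP_\nu\|^2.\end{aligned}$$
Only large $\nu$ contribute to the last sum, and for them $J_\nu=\widehat{\mathfrak g}_\nu$. In that range $\|AP_\nu\|^2$ has period $1$, and its sum over a period is $\|X\|^2$, by the definition of $\kappa$. By (4.2), the last sum equals $b\|X\|^2$. ∎

We record three consequences.

**Degrees.** The algebra $\mathcal N$ has no negative degrees. Hence $J$ contains all degrees greater than $1$, and $\mathcal A$ has degrees in $[0,1]$.

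**Degree zero.** The algebra $\mathcal N_0$ is $*$-stable, hence reductive, and it preserves $\mathcal A$. Its ideal $\mathfrak l=J_0$ is an orthogonal sum $\mathfrak l'\oplus\mathfrak z$, where $\mathfrak l'$ is semisimple and $*$-stable and $\mathfrak z=\mathcal A_0$ is central in $\mathcal N_0$. We have $[\mathfrak l,\mathcal A]\subset\mathcal A\cap[J,J]=0$. Taking adjoints gives $[\mathfrak l^*,\mathcal A]=0$.

**An inequality for $\theta$.** Choose a homogeneous orthonormal basis $\mathcal B$ of $J$ adapted to $\mathcal A\oplus[J,J]$. For $F\in\mathcal B$, put $\beta_F=1-\deg F$. Define
$$\mathcal A'=\{F\in\mathcal B\cap\mathcal A:0<\beta_F<1\},\qquad \mathcal C=\{F\in\mathcal B:\tfrac12<\beta_F<1\},$$
$$z=\dim\mathfrak z,\qquad M=N-\dim\mathfrak l,\qquad \eta=\sum_{\mathcal A'}\beta_F,\qquad \delta=\sum_{\mathcal C}(2\beta_F-1).$$
We claim that
$$\theta c\le z+\eta,\qquad c\ge M-\delta.\tag{4.3}$$

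The space $\operatorname{gr}_y\mathfrak n\oplus\epsilon^2\mathfrak g[\epsilon]$ normalises $J^1$. On passing from $J^1$ to $J$, the graded dimensions of the normaliser can only grow. Therefore
$$\operatorname{wt}_y\mathfrak n\le c+\sum_\beta\beta\dim(\mathcal N/J)_\beta=c+z+\eta .$$
Proposition 3.1 now gives the first inequality.

For the second, sum the identity $\nu=\frac12+|\nu-\frac12|-(1-2\nu)_+$ over the degrees of $\operatorname{gr}_y\mathfrak h$. As this space is Lagrangian, the middle terms add up to half of the corresponding sum over $\mathfrak d$. That half is at least $N/2$, because $|t-\frac12|+|t+\frac12|\ge1$. The terms $(1-2\nu)_+$ add up to at most $\dim\mathfrak l+\delta$. This proves (4.3).

## 5. Bounding $\theta$

Put $\rho=1+1/h$. We view homogeneous vectors as elements of $\mathfrak g$ by setting $\epsilon=1$. Let $\Pi_S$ denote the orthogonal projection of $\mathfrak g$ onto the span of $S$.

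Define a symmetric bilinear form $K$ on Hermitian operators by
$$K(\Pi_u,\Pi_v)=\|[u,v^*]\|^2\qquad\text{for unit vectors }u,v.$$
Then $K(1,a)=\operatorname{tr}a$, and $K(a,b)\ge0$ when $a,b\ge0$. Let $a_s$ be the part of $a$ that is symmetric with respect to $\kappa$. Thus $(\Pi_u)_s=\frac12(\Pi_u+\Pi_{u^*})$.

**Lemma 5.1.** The form $B(a,b)=K(a,b)+h^{-1}\operatorname{tr}(a_sb_s)$ is positive semidefinite.

*Proof.* Take an orthonormal basis of the compact form, with structure constants $c_{ijk}$. Then
$$K(a,a)=\sum c_{ijm}\,c_{klm}\,a_{ik}\,\overline{a_{jl}} .$$
Viewing $a$ in $\mathfrak g\otimes\mathfrak g$, this is the Hermitian form of the operator $1-C/2$, where $C$ is the Casimir operator of $\kappa$. This operator preserves $S^2\mathfrak g$ and $\bigwedge^2\mathfrak g$.

On $\bigwedge^2\mathfrak g$, the Jacobi identity turns the form into $\frac12\sum_m|\sum_{i,k}c_{ikm}a_{ik}|^2\ge0$. On $S^2\mathfrak g$, the largest eigenvalue of $C$ belongs to twice the highest root and equals $2+2/h$. So $1-C/2\ge-1/h$ there. ∎

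Call $a$ *admissible* if $a=\sum t_F\Pi_F$ with $0\le t_F\le1$, where $F$ runs over the elements of $\mathcal B$ with $0<\beta_F<1$.

**Lemma 5.2.** We have $hz\le M$. For admissible $a$ and $\lambda\ge0$,
$$K(a,a)\ge\Big(2\lambda\rho-\frac1{2h}\Big)\operatorname{tr}a-4\lambda K(a,\Pi_{\mathfrak l})-\lambda^2\big(\rho M-(3-h^{-1})z\big).\tag{5.1}$$
If $a$ involves only elements of $\mathcal A'$, then also
$$K(a,a)\ge\Big(2\lambda\rho-\frac1{2h}\Big)\operatorname{tr}a-\lambda^2\rho(M-hz).\tag{5.2}$$

*Proof.* The vectors occurring in $a$ span a $\kappa$-isotropic subspace of $\mathfrak g$. Indeed, two of them can pair nontrivially only if their degrees add up to $1$, and $J$ is Lagrangian. So $\operatorname{tr}a_s^2\le\frac12\operatorname{tr}a$. These vectors are also orthogonal to $\mathfrak l+\mathfrak l^*$.

Put $U_t=1-\Pi_{\mathfrak l'}-t\Pi_{\mathfrak z}$. Since $B(1,\cdot)=\rho\operatorname{tr}$,
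$$B(a,U_t)=\rho\operatorname{tr}a-K(a,\Pi_{\mathfrak l'})-tK(a,\Pi_{\mathfrak z}).$$
The last two terms vanish if $a$ involves only $\mathcal A'$. Moreover,
$$B(\Pi_{\mathfrak l'},\Pi_{\mathfrak l'})\le\rho\dim\mathfrak l',\qquad B(\Pi_{\mathfrak l'},\Pi_{\mathfrak z})=0,\qquad B(\Pi_{\mathfrak z},\Pi_{\mathfrak z})\le z/h .$$
Hence
$$0\le B(U_t,U_t)\le\rho M+z(\rho-2\rho t+t^2/h).$$
The right side is $\rho M-(3-h^{-1})z$ for $t=2$, and $\rho(M-hz)$ for $t=h+1$. Now expand $B(a-\lambda U_t,a-\lambda U_t)\ge0$ for these two values of $t$. ∎

Next we bound $K$ from above. Fix $F\in\mathcal B$ with $0<\beta_F<1$. Lemma 4.2 gives
$$1-\beta_F=\sum_{E\in\mathcal B}\|P[F,\overline E]\|^2=\sum_{E,E'\in\mathcal B}|(F,[\overline E,\overline{E'}])|^2 .$$
The last summand is symmetric in $E,E'$, and it vanishes unless $\beta_E+\beta_{E'}=\beta_F$. The function $w(t)=\min(1,t_+)$ satisfies $w(t)+w(1-t)=1$. Therefore
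$$1-\beta_F=2\sum_{E\in\mathcal B}w(\beta_E/\beta_F)\,\|P[F,\overline E]\|^2.\tag{5.3}$$

If $E\in\mathcal A$, then $\overline E$ normalises $J$. If $\beta_E>\beta_F$, then $[F,\overline E]$ has degree greater than $1$. In both cases $[F,\overline E]\in J$, so
$$\|P[F,\overline E]\|^2=K(\Pi_F,\Pi_E).\tag{5.4}$$

Let $S$ be either $\mathcal C$ or $\mathcal E=\mathcal C\cap[J,J]$. Its span is $\mathcal N_0$-stable. In degree $1$, the operator $1-P$ projects onto $\overline{\mathfrak l}$, and $\langle[F,\overline E],\overline X\rangle=\langle[X,F],E\rangle$ for $X\in\mathfrak l$. Hence
$$\sum_{F,E\in S,\ \beta_F=\beta_E}\|(1-P)[F,\overline E]\|^2=K(\Pi_S,\Pi_{\mathfrak l}).$$

Sum the right side of (5.3) over $F\in S$. The terms with $E\in\mathfrak l$ give $2K(\Pi_S,\Pi_{\mathfrak l})$. Among the terms with $E\in S$, keep those with $\beta_E>\beta_F$, and keep half of each term with $\beta_E=\beta_F$. This shows that
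$$\text{the terms with }E\in S\cup\mathfrak l\text{ total at least }K(\Pi_S,\Pi_S)+K(\Pi_S,\Pi_{\mathfrak l}).\tag{5.5}$$

**Proposition 5.3.** We have
$$\eta\le\tfrac9{64}\rho(M-hz),\qquad \delta\le\tfrac18\big(\rho M-(3-h^{-1})z\big),\tag{5.6}$$
and, with an absolute implied constant,
$$\eta+0.15\,\delta\le(0.1469+O(1/h))M.\tag{5.7}$$

*Proof.* Put $a_t=\sum_{F\in\mathcal A',\,\beta_F>t}\Pi_F$. Multiply (5.3) by $\beta_F$, sum over $\mathcal A'$, and keep only the terms with $E\in\mathcal A'$. This gives
$$\int_0^1(1-2t)\operatorname{tr}a_t\,dt=\sum_{\mathcal A'}\beta_F(1-\beta_F)\ge2\int_0^1K(a_t,a_t)\,dt .$$
Apply (5.2) with $\lambda_t=(3\rho-4t)_+/(8\rho)$. Since $4\rho\lambda_t-\rho+2t\ge\rho/2$ and $\int_0^\infty\lambda_t^2\,dt=9\rho/256$, we obtain
$$\frac\rho2\,\eta\le2\rho(M-hz)\cdot\frac{9\rho}{256}.$$
This is the bound on $\eta$.

By (5.5),
$$\sum_{\mathcal C}(1-\beta_F)\ge K(\Pi_{\mathcal C},\Pi_{\mathcal C})+K(\Pi_{\mathcal C},\Pi_{\mathfrak l}).$$
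By (5.1) with $\lambda=\frac14$, the right side is at least $\frac12|\mathcal C|-\frac1{16}(\rho M-(3-h^{-1})z)$. This gives the bound on $\delta$.

For (5.7), add the identities (5.3) with multiplier $2\beta_F$ for $F\in\mathcal A'$ and multiplier $1$ for $F\in\mathcal E$. Consider a pair $F\in\mathcal A'$, $E\in\mathcal E$. By (5.4), $K(\Pi_F,\Pi_E)$ receives a coefficient of at least $4\beta_F$ if $\beta_E>\beta_F$, and at least $2$ otherwise. In both cases this is at least $4\min(\beta_F,\frac12)$.

Put $b_t=a_t+\frac12\mathbf 1_{t<1/2}\Pi_{\mathcal E}$. Together with (5.5), the above gives
$$\sum_{\mathcal A'}2\beta_F(1-\beta_F)+\sum_{\mathcal E}(1-\beta_F)\ge4\int_0^1K(b_t,b_t)\,dt+K(\Pi_{\mathcal E},\Pi_{\mathfrak l}).$$
Apply (5.1) with $\lambda_t=\frac18(3-4t+0.3\cdot\mathbf 1_{t>1/2})_+$. Since $\int_0^{1/2}\lambda_t\,dt=\frac18$, the terms $K(\Pi_{\mathcal E},\Pi_{\mathfrak l})$ cancel. Also $\operatorname{tr}b_t\le M$, and
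$$8\int_0^\beta\lambda_t\,dt\ge3\beta-2\beta^2+0.15(2\beta-1)_+ .$$
We conclude that
$$\sum_{\mathcal A'}\big(\beta_F+0.15(2\beta_F-1)_+\big)+\tfrac12\sum_{\mathcal E}(2\beta_F-1)\le4M\int_0^1\lambda_t^2\,dt+O(M/h).$$
Finally, $4\int_0^1\lambda_t^2\,dt=(26+1.3^3)/192<0.1469$. ∎

**Corollary 5.4.** We have $\theta\le\vartheta(h)$, and $\theta\le0.147$ for all sufficiently large $h$. For $B_2$ we have $\theta<3/10$, and for $G_2$ we have $\theta\le5/24$.

*Proof.* Since $\theta c>0$, we have $z+\eta>0$, and so $M>0$. By (4.3),
$$\theta\le\frac{z+\eta}{M-\delta}.$$
Substituting (5.6) gives a fractional linear function of $z/M\in[0,1/h]$ with positive denominator. Its values at the endpoints are the two terms of $\vartheta(h)$. For large $h$, (5.7) and $z\le M/h$ give $z+\eta\le0.147(M-\delta)$.

Now let $r=2$. If $z=0$, the bound above is $9/40$ for $B_2$ and $5/24$ for $G_2$.

If $z>0$, then $\mathfrak l$ and $\mathcal A'$ centralise a nonzero semisimple element of $\mathfrak z$. Its centraliser is a Cartan subalgebra or a copy of $\mathfrak{gl}_2$. The part of non-integral degree of this centraliser is $\kappa$-nondegenerate of dimension at most $2$, so $|\mathcal A'|\le1$ by isotropy. There are three cases:

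- $\dim\mathfrak l=z=1$, and $z+\eta\le2$;
- $\mathfrak l$ is a Cartan subalgebra, and $z+\eta=2$;
- $\mathfrak l\cong\mathfrak{gl}_2$, and $z+\eta=1$.

In each case $(z+\eta)/M\le2/(N-2)$ and $\delta<\rho M/8$. Hence
$$\theta<\frac2{(1-\rho/8)(N-2)},$$
which is $3/10$ for $B_2$ and $16/81<5/24$ for $G_2$. ∎

## 6. From the Lie algebra to $\mathbf G(\mathbb Z_p)$

The orbit method does not apply to $G=\mathbf G(\mathbb Z_p)$ itself. To control the Euler product, we need a comparison that is uniform in $p$.

**Proposition 6.1.** For fixed $s>0$ and all large $p$,
$$\zeta_G(s)-1\ll\mathcal Z_p(s)-1,$$
with an implied constant independent of $p$.

Let $G^1$ be the first congruence subgroup. We use three known facts, all valid for large $p$.

**(F1) The orbit method** [GS; AKOV2, §4]. If $G^1\le Q\le G$ is pro-$p$, then $\mathfrak q=\log Q$ is a Lie lattice with $|\mathfrak q:pL|=|Q:G^1|$. The irreducible characters of $Q$ are the functions $|\Omega|^{-1/2}\sum_{\psi\in\Omega}\psi\circ\log$, for coadjoint orbits $\Omega\subset\widehat{\mathfrak q}$. Here $|\Omega|=|\mathfrak q:\mathfrak q_\psi|$.

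**(F2) Nori's theorem** [No]. Let $G^1\le I\le G$. Let $Q=O_p(I)$ be its largest normal pro-$p$ subgroup, and let $I^+$ be generated by its pro-$p$ elements. The logarithms of these elements span a Lie lattice $\mathfrak i$. There is a simply connected semisimple group $\mathbf S$ over $\mathbb F_p$ such that $I^+/Q$ is a central quotient of $\mathbf S(\mathbb F_p)$ and $\mathfrak i/\mathfrak q$ is its Lie algebra $\mathfrak s$. The group $I$ acts on $\mathbf S$ by algebraic automorphisms. Since $p$ is large, $\mathbf S(\mathbb F_p)$ has trivial Schur multiplier and $H^1(\mathfrak s,\mathbb F_p)=H^2(\mathfrak s,\mathbb F_p)=0$.

**(F3) Lusztig's parametrisation** [DM]. The irreducible characters of $\mathbf S(\mathbb F_p)$ can be divided among the $O(1)$ classes of possibly twisted Levi subgroups $\mathbf M$. Each $\mathbf M$ receives $O(p^{\dim Z(\mathbf M)})$ characters, all of degree $\gg p^{(\dim\mathbf S-\dim\mathbf M)/2}$. To obtain this, assign each Lusztig series to the dual of the smallest Levi subgroup containing the connected centraliser of its parameter.

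Define $\mathcal Z_{\mathfrak s}$ as in (2.1). The semisimple elements of $\mathfrak s$ with centraliser conjugate to $\mathbf M$ contribute
$$\gg p^{\dim Z(\mathbf M)-s(\dim\mathbf S-\dim\mathbf M)/2}$$
to $\mathcal Z_{\mathfrak s}(s)$. For $\mathbf S=\mathbf M=\mathbf G$, the $O(1)$ nontrivial characters have degree $\gg p^{h-1}$ [LS]. They are matched by the minimal nilpotent orbit, which has dimension $2h-2$. Therefore
$$\zeta_{\mathbf S(\mathbb F_p)}(s)\ll\mathcal Z_{\mathfrak s}(s),\qquad \zeta_{\mathbf G(\mathbb F_p)}(s)-1\ll\mathcal Z_p(s)-1.\tag{6.1}$$

*Proof of Proposition 6.1.* **Branches.** We use Avni's decomposition tree [Av]. A *branch* is a sequence $(Q_0,\pi_0),\dots,(Q_k,\pi_k)$ built as follows. Start with $Q_0=G^1$. Each $\pi_j$ is an irreducible character of $Q_j$, lying over $\pi_{j-1}$ if $j>0$. Let $I_j\le G$ be the stabiliser of the pairs up to index $j$, and put $Q_{j+1}=O_p(I_j)$. Stop when $O_p(I_k)=Q_k$.

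Write $I,Q,\pi$ for the last terms, and $\Omega$ for the orbit of $\pi$. By Clifford theory,
$$\zeta_G(s)=\sum_{\text{branches}}|G:I|^{-1-s}\sum_{\tau\in\operatorname{Irr}(I|\pi)}(\dim\tau)^{-s}.$$
Restricting $\tau$ to $I^+$ and using (F2) and (6.1), we see that a branch contributes
$$\ll|G:I|^{-1-s}\,|\Omega|^{-s/2}\,|I:I^+|\,\mathcal Z_{\mathfrak s}(s).\tag{6.2}$$

By (F1), each $\Psi\in\widehat L$ also determines a unique branch, by successive restriction. The characters belonging to a given branch are exactly those with $\Psi|_{\mathfrak q}\in\Omega$. The branch with $\pi_0=1$ contains $\Psi=1$. It contributes $\zeta_{\mathbf G(\mathbb F_p)}(s)$ to $\zeta_G(s)$, and so is covered by (6.1). It remains to show that every other branch contributes at least a constant times (6.2) to the sum (2.1).

**A torus.** Fix $\psi\in\Omega$, so that $I=Q\cdot\operatorname{Stab}_I(\psi)$. Let $C$ be the kernel of the action of $I$ on $\mathbf S$. Then $CI^+$ has bounded index in $I$, and $C/Q$ has order prime to $p$. By Schur–Zassenhaus, $C/Q$ lifts to a finite subgroup fixing $\psi$.

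This lift has a subgroup $A$ of bounded index that lies in a maximal $\mathbb Z_p$-torus. Indeed, Jordan's theorem gives an abelian subgroup of bounded index. Its reduction normalises a maximal $\mathbb F_p$-torus [SS, II.5.16], so a subgroup of bounded index lies in that torus. The torus lifts to $\mathbb Z_p$, and any two lifts of a $p'$-group are conjugate. In particular, $|I:I^+|\ll|A|$.

In this torus, take the identity component of $\bigcap\ker(\gamma-\gamma')$, over all $\gamma,\gamma'\in\Phi\cup\{0\}$ that agree on $A$. Let $\mathfrak a\subset L$ be its Lie lattice, of rank $d$. The number of components is bounded, so $|A|\ll p^d$.

After an unramified extension, $\mathfrak a$ acts by scalars on each weight space of $A$, and by zero on the trivial one. As $A$ has order prime to $p$, centralises $\mathfrak s$ and fixes $\psi$,
$$[\mathfrak a,\mathfrak i]\subset[A,\mathfrak i]=[A,\mathfrak q]\subset\ker\psi .$$
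An element of $\mathfrak a\cap\mathfrak i$ therefore has central image in $\mathfrak s$, and so lies in $\mathfrak q$. Modulo $p$ it is then both nilpotent and semisimple. Thus $\mathfrak a\cap\mathfrak i=p\mathfrak a$.

Put $\mathfrak j=\mathfrak i+\mathfrak a$. Since $|G:Q|\asymp|L:\mathfrak q|$, we obtain
$$|\mathfrak j:\mathfrak q|=p^d|\mathfrak s|,\qquad |I:I^+|\ll p^d,\qquad |L:\mathfrak j|\ll|G:I|.\tag{6.3}$$

**Extensions of $\psi$.** Put $\mathfrak k=\{X\in\mathfrak i:\psi([X,\mathfrak q])=1\}$. Every unipotent element of $I^+/Q$ lifts to a pro-$p$ element fixing $\psi$, whose logarithm lies in $\mathfrak k$. Hence $\mathfrak i=\mathfrak q+\mathfrak k$ and $\mathfrak k/\mathfrak q_\psi\cong\mathfrak s$.

Let $\Psi\in\widehat L$ extend $\psi$. The form $\Psi([\cdot,\cdot])$ on $\mathfrak k$ descends to a $2$-cocycle on $\mathfrak s$. This cocycle equals $\xi([\cdot,\cdot])$ for a unique $\xi\in\widehat{\mathfrak s}$. Multiplying $\Psi$ by characters of $L/\mathfrak q$ shows that each $\xi$ arises from exactly $|L:\mathfrak j|p^d$ extensions.

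The summands of $\mathfrak j=\mathfrak q+\mathfrak k+\mathfrak a$ are mutually orthogonal for this form, and $\mathfrak a$ is isotropic. So the radical of the form on $\mathfrak j$ has index $|\Omega|\,|\mathfrak s:\mathfrak s_\xi|$ in $\mathfrak j$. A maximal isotropic subgroup of $\mathfrak j$ is isotropic in $L$, which gives
$$|L:L_\Psi|\le|L:\mathfrak j|^2\,|\Omega|\,|\mathfrak s:\mathfrak s_\xi| .$$
Summing over $\Psi$ and over the $|\Omega|$ conjugates of $\psi$, we find that the branch contributes at least
$$|L:\mathfrak j|^{-1-s}\,|\Omega|^{-s/2}\,p^d\,\mathcal Z_{\mathfrak s}(s)$$
to (2.1). By (6.3), this dominates (6.2). ∎

Combining Proposition 6.1 with (2.2) gives
$$\alpha(\mathbf G(\mathbb Z_p))\le2\theta,\qquad \alpha_\Phi\le2\theta^*.\tag{6.4}$$

## 7. Proofs of the theorems

**Lemma 7.1.** Each $d_i$ is even and at least $2h-2$. If $d_i<4h-4$, then some Levi subgroup $\mathbf M\subseteq\mathbf G$ satisfies $e_i\le\dim Z(\mathbf M)$ and $d_i\ge N-\dim\mathbf M$.

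*Proof.* Near a general point of $E_i=\{t=0\}$, take coordinates $(t,u)$ and write $x=t^{-m}\xi(t,u)$, with $m\ge1$ and $\xi(0,u)\ne0$. Then $d_i$ is the sum of the pole orders of the elementary divisors of $\operatorname{ad}x$. These come in pairs, since $\operatorname{ad}x$ is skew for $\kappa$. Also
$$d_i\ge m\cdot\operatorname{rank}\operatorname{ad}\xi(0,u)\ge m(2h-2).$$

If $d_i<4h-4$, then $m=1$ and $d_i=\operatorname{rank}\operatorname{ad}\xi(0,u)$. Let $V$ be the cone swept out by the lines through the points $\xi(0,u)$. We have
$$dx=t^{-N-1}\det(t\partial_t\xi-\xi,\ \partial_u\xi)\,dt\,du .$$
At $t=0$ the columns are tangent to $V$, so the determinant vanishes to order at least $N-\dim V$. Thus $d_i+e_i\le\dim V$.

Let $\mathbf M$ be the centraliser of the semisimple part of a general element of $V$. Jordan decomposition and the finiteness of the number of nilpotent orbits give $\dim V\le d_i+\dim Z(\mathbf M)$ and $d_i\ge N-\dim\mathbf M$. ∎

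**Proof of Theorem A.** The group $\mathbf G(\mathbb F_p)$ has $\gg p^r$ irreducible principal series characters, of degree $\asymp p^{|\Phi^+|}$. So $\alpha_\Phi\ge(r+1)/|\Phi^+|$. Put $c_\Phi=(r+1)/|\Phi|$. By (6.4), it remains to show that $e_i+1\le c_\Phi d_i$ for every $i$.

First let $d_i<4h-4$, and put $k=\dim Z(\mathbf M)$ as in Lemma 7.1. It suffices to show $k+1\le c_\Phi d_i$.

- If $k=0$, this follows from $d_i\ge2h-2$.
- In type $A_{n-1}$, we have $c_\Phi=1/(n-1)$. For $1\le k\le n-1$, we have $d_i\ge k(2n-k-1)\ge(k+1)(n-1)$.
- In rank two, $d_i\ge|\Phi|-2$ if $k=1$, and $d_i\ge|\Phi|$ if $k=2$. Both suffice.

For $d_i\ge4h-4$, compare Corollary 5.4 with the last column of the following table.

| $\Phi$ | $h$ | $c_\Phi$ | bound for $\theta$ | minimum of $\lfloor c_\Phi d\rfloor/d$ over even $d\ge4h-4$ |
|---|---|---|---|---|
| $A_3$ | 4 | $1/3$ | $\le32/119$ | $2/7$ |
| $A_4$ | 5 | $1/4$ | $\le5/23$ | $2/9$ |
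| $B_2$ | 3 | $3/8$ | $<3/10$ | $3/10$ |
| $G_2$ | 4 | $1/4$ | $\le5/24$ | $3/14$ |

In each row, $\theta$ is strictly less than the last entry. Hence $e_i\le\theta d_i<\lfloor c_\Phi d_i\rfloor$. Since $e_i$ is an integer, $e_i+1\le c_\Phi d_i$. ∎

**Proof of Theorem B.** Lemma 7.1 gives $\theta^*\le\theta+1/(2h-2)$. Together with (6.4) and Corollary 5.4, this proves (1) and the upper bounds in (3).

For (2), the case $B_2$ and sharpness follow from Theorem A. In all other cases $h\ge4$, so $\theta\le\vartheta(4)=32/119$ and $d_i\ge6$. If $d_i=6$, then $e_i\le1$. If $d_i=8$, then $e_i\le2$. If $d_i\ge10$, then $(e_i+1)/d_i\le32/119+1/10<3/8$. Thus $\theta^*\le3/8$.

For the lower bounds in (3), use $\alpha_\Phi\ge\alpha(\mathbf G(\mathbb Z_p))$ and Proposition 2.1. In type $A_{n-1}$, take $y$ to be half the $\lfloor n/2\rfloor$-th fundamental coweight. This gives $\lfloor n^2/4\rfloor/(n^2-1)$. In types $B_r$, $C_r$, $D_r$, take $y=(\frac14,\dots,\frac14)$ in the standard coordinates. This gives, respectively,
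$$\frac r{4r+2},\qquad \frac{r+1}{4r+2},\qquad \frac{r-1}{4r-2}.$$
All four bounds tend to $1/4$. ∎
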